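\documentclass[12pt,reqno]{amsart}
\usepackage[margin=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint,enumerate}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}

\begin{document}
\title[Bounded Morse index solutions to the MEMS problem]{Regularity of bounded Morse index solutions to the MEMS problem in the optimal dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study solutions $0\le u<1$ of $-\Delta u=\lambda f(u)$, where $f$ is nonnegative, nondecreasing, convex, and nonintegrable near $1$. For $3\le n\le 6$ we prove that a bound on the Morse index keeps $u$ uniformly away from $1$, in the interior and up to the boundary of any smooth domain. No Crandall-Rabinowitz, growth, or asymptotic condition is placed on $f$. The case of index zero answers an open problem of Bruera and Cabr\'e.

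The range of dimensions is optimal at both ends. In the plane the result holds when $\log f(t)=o(1/(1-t))$, and we show that it fails, for solutions of index at most one, if $o$ is replaced by $O$.

As a consequence, for every such $f$ with $f(0)>0$ and $3\le n\le6$, the solution branch of the Dirichlet problem contains infinitely many degenerate solutions, and in a ball it turns infinitely many times. We also prove that, in every dimension $n\geq3$, solutions of bounded index are equicontinuous and their limits are locally stable.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Overview of the setting and results}
Let $\Omega\subset\R^n$, $n\ge2$, and $\lambda>0$. We consider the equation
\begin{equation}\label{eq}
-\Delta u=\lambda f(u),\qquad 0\le u<1\qquad\text{in }\Omega,
\end{equation}
where
\begin{equation}\label{H1}
f\in C^1([0,1))\ \text{ is nonnegative, nondecreasing, and convex,}
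\end{equation}
and its primitive $F(t)=\int_0^tf$ satisfies
\begin{equation}\label{H2}
F(1)=+\infty .
\end{equation}
For $f(u)=(1-u)^{-2}$, the function $u$ is the deflection of the membrane of a microelectromechanical system (MEMS), $\lambda$ measures the applied voltage, and the level $u=1$ corresponds to touchdown on the ground plate; see \cite{EGGbook}. Unless we say otherwise, solutions are of class $C^2$.

The \emph{Morse index} $\ind(u,\Omega)$ is the largest dimension of a space of Lipschitz functions, compactly supported in $\Omega$, on which
\[
Q_u(\xi)=\int_\Omega\bigl\{|\nabla\xi|^2-\lambda f'(u)\xi^2\bigr\}\,dx
\]
is negative definite. A solution is \emph{stable} if its index is zero.

When $f(0)>0$, the solutions of the Dirichlet problem
\begin{equation}\label{Dir}
-\Delta u=\lambda f(u)\quad\text{in }\Omega,\qquad u=0\quad\text{on }\partial\Omega
\end{equation}
contain a connected branch that starts at $(\lambda,u)=(0,0)$ and along which $\max u$ gets arbitrarily close to $1$. Its first portion consists of stable solutions. For power nonlinearities in a ball of low dimension, Joseph and Lundgren \cite{JL} found that the branch then turns back infinitely many times, the index increasing at each turn. The regularity of the extremal solution says that the \emph{first} turn occurs before touchdown. We ask whether \emph{all} of them do, for general nonlinearities and domains. That is, does a bound on the index prevent touchdown?

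For stable solutions, Bruera and Cabr\'e \cite{BC} gave a positive answer up to the optimal dimension $n=6$ under the Crandall-Rabinowitz type condition
\begin{equation}\label{CR}
\liminf_{t\to1^-}\frac{f(t)f''(t)}{f'(t)^2}>1,
\end{equation}
and posed the removal of \eqref{CR} as an open problem. Peng and Villegas \cite{PV} solved it for radial solutions. Figalli and Franceschini \cite{FF} developed a partial regularity theory for stable solutions with convex nonlinearities. It includes their continuity in all dimensions and a universal $C^{1,1}$ estimate in the plane, while its bounds for the singular set depend on the asymptotic behavior of $f$.

For unstable solutions, the results we know require $f$ to behave like a model nonlinearity. When $f(u)=(1-u)^{-2}$ and $2\le n\le7$, compactness was proved by Esposito, Ghoussoub, and Guo \cite{EGG} for index one and by Esposito \cite{E} for any bounded index. Infinitely many turning points in the ball were obtained by Guo and Wei \cite{GW} for this nonlinearity, and by Ghergu and Miyamoto \cite{GM} for a class of nonlinearities with prescribed asymptotics. These proofs rest on a limiting scale invariant equation, which is not available under \eqref{H1}--\eqref{H2}.

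For nonlinearities defined on all of $\R$, Figalli and Zhang \cite{FZ} used the estimates of Cabr\'e, Figalli, Ros-Oton, and Serra \cite{CFRS} to bound finite index solutions in convex domains when $3\le n\le9$ and $f$ is supercritical. Le \cite{Le} extended this to star-shaped domains. An $L^\infty$ bound carries no information for \eqref{eq}. Moreover, rescalings of a singular $f$ near the level $1$ need not be supercritical: they may converge, for instance, to $t_+$.

In this article we answer the question for every $f$ satisfying \eqref{H1}--\eqref{H2}, in every smooth bounded domain, when $3\le n\le6$. In the plane we find the growth rate of $f$ at which the answer changes.

\subsection{Two obstructions to compactness}\label{sub:obs}
The first obstruction is the existence of singular stable solutions. The function $1-|x|$ solves $-\Delta u=(n-1)/(1-u)$ and, by Hardy's inequality, it is stable exactly when $n\ge7$. Likewise, for $n\ge3$ and $p>0$ small, $1-|x|^{2/(1+p)}$ is a stable solution for a multiple of the integrable nonlinearity $(1-u)^{-p}$; see \cite[Section 1.2]{BC}. Thus neither $n\le6$ nor \eqref{H2} can be dropped below.

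The second obstruction is invisible to stable solutions. If $f'$ increases abruptly at some level, the equation admits a small bump at that level, similar to the solutions of the plasma equation $-\Delta U=U_+$. Such a bump costs one unit of Morse index. For $n\ge3$ it has a decaying tail. For $n=2$ the tail is logarithmic, and a bump of tiny amplitude can produce a spike of height of order one. This leads to the condition
\begin{equation}\label{H3}
\text{either}\quad n\ge3,\qquad\text{or}\quad n=2\ \text{ and }\ \lim_{t\to1^-}(1-t)\log f(t)=0 .
\end{equation}

\subsection{Main results}
Our interior estimate involves no boundary condition.

\begin{theorem}\label{thm:int}
Let $2\le n\le6$ and assume \eqref{H1}, \eqref{H2}, and \eqref{H3}. Let $u$ be a solution of \eqref{eq} in $B_1\subset\R^n$, with $\Lambda^{-1}\le\lambda\le\Lambda$ and $\ind(u,B_1)\le k$.

Then,
\[
\|u\|_{L^\infty(B_{1/2})}\le C<1
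\]
for some constant $C$ depending only on $n$, $f$, $k$, and $\Lambda$.
\end{theorem}

The global estimate is uniform in $\lambda$ and requires no geometric condition on the domain.

\begin{theorem}\label{thm:glob}
Let $2\le n\le 6$, let $\Omega\subset\R^n$ be a smooth bounded domain, and assume \eqref{H1}, \eqref{H2}, \eqref{H3}, and $f(0)>0$. Let $\lambda>0$ and let $u\in C(\overline\Omega)\cap C^2(\Omega)$, $0\le u<1$, be a solution of \eqref{Dir} with $\ind(u,\Omega)\le k$.

Then,
\[
\|u\|_{L^\infty(\Omega)}\le C<1
\]
for some constant $C$ depending only on $\Omega$, $f$, and $k$.
\end{theorem}

It has the following consequences for the bifurcation diagram.

\begin{corollary}\label{cor}
Let $n$, $\Omega$, and $f$ be as in Theorem~\ref{thm:glob}.
\begin{enumerate}[(i)]
\item For every $k\ge1$, the connected component of the solution set of \eqref{Dir} through $(0,0)$ contains a solution at which the $k$-th Dirichlet eigenvalue of $-\Delta-\lambda f'(u)$ vanishes. In particular, it contains infinitely many degenerate solutions.
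\item If $\Omega=B_1$, and $\lambda=\lambda(s)$ is the solution curve parametrized by $s=u(0)\in(0,1)$, then $\lambda'$ changes sign infinitely many times as $s\to1$.
\item For every $k$ there is $\lambda_k>0$ such that, for $\lambda<\lambda_k$, problem \eqref{Dir} has at most one solution of index at most $k$.
\end{enumerate}
\end{corollary}

The planar condition in \eqref{H3} is sharp.

\begin{theorem}\label{thm:2d}
There is $f\in C^\infty([0,1))$ satisfying \eqref{H1}, \eqref{H2}, $f(0)=1$, and
\[
\sup_{0\le t<1}(1-t)\log f(t)<+\infty,
\]
for which problem \eqref{Dir} in the unit disk of $\R^2$, with $\lambda=1$, has solutions $u_j$ with $\ind(u_j,B_1)\le1$ and $u_j(0)\to1$.
\end{theorem}

Theorem~\ref{thm:int} follows from two independent results. The first one holds in all dimensions. It shows that solutions of bounded index create no singularities other than those of stable solutions. We set $f(1)=f'(1)=+\infty$.

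\begin{theorem}\label{thm:comp}
Let $n\ge2$. Assume \eqref{H1}, \eqref{H3}, and $f(t)\to+\infty$ as $t\to1^-$. Let $u_j$ be solutions of \eqref{eq} in $B_1$ with parameters $\lambda_j\to\lambda>0$ and with $\ind(u_j,B_1)\le k$.

Then, a subsequence converges locally uniformly to a function $u\in C(B_1)\cap H^1_{\rm loc}(B_1)$ such that $f(u),f'(u)\in L^1_{\rm loc}(B_1)$ and $-\Delta u=\lambda f(u)$ in the sense of distributions. Moreover, $u$ is stable in a neighborhood of each point of $B_1$.
\end{theorem}

The second one is the interior estimate of \cite{BC}, with neither \eqref{CR} nor convexity, and with a constant that does not depend on $f$.

\begin{theorem}\label{thm:stable}
Let $n\le6$, and let $f\in C^1([0,1))$ be nonnegative and nondecreasing. Let $0\le u<1$ be a stable solution of $-\Delta u=f(u)$ in $B_1\subset\R^n$.

Then,
\[
\|F(u)\|_{L^\infty(B_{1/2})}\le C\|u\|_{L^1(B_1)}^2
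\]
for some universal constant $C$.
\end{theorem}

\begin{remark}
The restriction $n\le6$ and condition \eqref{H2} enter Theorems~\ref{thm:int} and~\ref{thm:glob} only through Lemma~\ref{lem:weak}. Hence these theorems and Corollary~\ref{cor} hold for every $n\geq3$ and every unbounded $f$ as in \eqref{H1} for which continuous stable weak solutions never reach the level $1$. Our constants in these two theorems come from a compactness argument and are not explicit. We do not know whether convexity can be removed from them.
\end{remark}

\subsection{Structure of the proofs}
The starting point is that, since $u<1$, convexity allows us to control $f(u)$ by an arbitrarily small multiple of $f'(u)$. Indeed, for every $c\in(0,1)$,
\begin{equation}\label{convex}
f(u)\le f(1-c)+\bigl(c-(1-u)\bigr)_+f'(u)\le f(1-c)+c\,f'(u).
\end{equation}
In turn, the index controls the mass of $f'(u)$. To see this we use the method of Grigor'yan, Netrusov, and Yau. By \cite[Theorem 1.1]{GNY}, given a finite nonatomic measure $\mu\neq0$ on $\R^n$ and an integer $N\ge1$, there are annuli $A_i=\{a_i\le|x-p_i|<b_i\}$, $1\le i\le N$, with $0\le a_i<b_i$, such that $\mu(A_i)\ge c_n\mu(\R^n)/N$ and the sets $2A_i=\{a_i/2\le|x-p_i|<2b_i\}$ are disjoint.

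\begin{lemma}\label{lem:mass}
Assume \eqref{H1}. Let $u$ solve \eqref{eq} in $B_{2r}\subset\R^n$, $n\geq2$, with $\ind(u,B_{2r})\le k$. Then, for every $c\in(0,1)$,
\begin{align}
r^{2-n}\int_{B_r}\lambda f'(u)\,dx&\le C(k+1),\label{massV}\\
r^{2-n}\int_{B_r}\lambda f(u)\,dx&\le C\bigl((k+1)c+\lambda r^2f(1-c)\bigr),\label{massf}
\end{align}
where $C$ depends only on $n$.
\end{lemma}

\begin{proof}
Apply the decomposition above to $\mu=\lambda f'(u)\mathbf 1_{B_r}dx$, which we may assume nonzero, with $N=k+1$. Take Lipschitz functions $0\le\varphi_i\le1$, equal to $1$ on $A_i$ and vanishing outside $2A_i$, with $\int|\nabla\varphi_i|^n\le C$. Let $\eta$ be a standard cut-off for $B_r$ in $B_{2r}$. By H\"older's inequality, $\int|\nabla(\varphi_i\eta)|^2\le Cr^{n-2}$. The form $Q_u$ is diagonal on the $k+1$ functions $\varphi_i\eta$, so $Q_u(\varphi_i\eta)\ge0$ for some $i$. Hence $\mu(A_i)\le Cr^{n-2}$, which gives \eqref{massV}. Then \eqref{massf} follows from \eqref{convex}.
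\end{proof}

By \eqref{massf}, the spherical means of $u$ vary little across any single small dyadic scale. They could still drift over many scales, as they do in Theorem~\ref{thm:2d}. In Section~\ref{sec:comp} we exclude this. As is customary in finite index problems (see, e.g., \cite{FZ}), all but a bounded number of dyadic annuli are stable. On those annuli a De Giorgi argument bounds the right-hand side of the equation. The remaining ones contribute little, by \eqref{massf} and \eqref{H3}. This gives Theorem~\ref{thm:comp}.

Theorem~\ref{thm:stable} is proved in Section~\ref{sec:stable}. We write $F(u(0))$ as a weighted integral of $|\nabla u|^2$ and $u_r^2$, by the Pohozaev identity whose radial version is used in \cite{PV}. We then test stability with the radial and the tangential derivatives of $u$, in the spirit of \cite{CFRS}. These test functions alone give no information at the relevant scaling, since linear functions are stable. The additional ingredient is that $f'\ge0$ improves the stability inequality by a term that measures, in $H^{-1}$, how far the test function is from solving the linearized equation. In cylindrical coordinates, the resulting quadratic form can be diagonalized explicitly.

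Section~\ref{sec:bdry} contains the global results, which require no boundary regularity theory for stable solutions. Theorem~\ref{thm:2d} is proved in the Appendix.

\section{Compactness through the mass of the Laplacian}\label{sec:comp}
In this section we write
\[
v=1-u,\qquad h=\lambda f(u),\qquad V=\lambda f'(u),
\]
so that $0<v\le1$ and $\Delta v=h\ge0$. We first show that, at small scales, a stable solution that is away from $1$ in measure is away from $1$ pointwise.

\begin{lemma}\label{lem:DG}
Assume \eqref{H1}. There is $\varepsilon_0>0$, depending only on $n$, with the following property. Let $u$ be a stable solution of \eqref{eq} in $B_r(y)$, and let $m\in(0,1/2)$ satisfy
\[
\lambda r^2f(1-m/2)\le m,\qquad |\{v<2m\}\cap B_r(y)|\le\varepsilon_0r^n .
\]
Then $v(y)\ge m$.
\end{lemma}

\begin{proof}
By scaling we may take $B_r(y)=B_1$. For $\sigma\in[m,2m]$ let $z=(\sigma-v)_+$. Since $(m/2-v)_+\le z/2$, inequality \eqref{convex} with $c=m/2$ gives $h\le m+Vz/2$. Hence, for every cut-off $0\le\eta\le1$, the equation and stability yield
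\[
\int|\nabla(z\eta)|^2=\int z^2|\nabla\eta|^2+\int hz\eta^2\le\int z^2|\nabla\eta|^2+m\int z\eta^2+\frac12\int|\nabla(z\eta)|^2 .
\]
Since $z\le2m$, we deduce
\[
\int|\nabla(z\eta)|^2\le Cm^2\bigl(1+\|\nabla\eta\|_\infty^2\bigr)\,|\{z\eta>0\}| .
\]
Let $\sigma_j=m+2^{-j}m$, $r_j=\frac12+2^{-j-1}$, and $Y_j=|\{v<\sigma_j\}\cap B_{r_j}|$. We use the last bound with $\sigma=\sigma_j$ and a cut-off for $B_{r_{j+1}}$ in $B_{r_j}$. Together with the Faber-Krahn inequality, it gives $Y_{j+1}\le C16^jY_j^{1+2/n}$. If $Y_0\le\varepsilon_0$ is small, then $Y_j\to0$, and thus $v\ge m$ in $B_{1/2}$.
\end{proof}

The next approximate mean value property is the key step.

\begin{proposition}\label{prop:mean}
Let $f\not\equiv0$ satisfy \eqref{H1} and \eqref{H3}. For every $\delta>0$ there is $R_0>0$, depending only on $n$, $f$, $k$, $\Lambda$, and $\delta$, such that the following holds. If $R\le R_0$, $\lambda\le\Lambda$, and $u$ solves \eqref{eq} in $B_{2R}(x_0)$ with index at most $k$, then
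\[
0\le u(x_0)-\fint_{\partial B_R(x_0)}u\le\delta .
\]
\end{proposition}

\begin{proof}
We take $x_0=0$, $\delta<1$, $R\le1$, and set $m=\delta/4$. The constants $C$ may depend on $n$, $k$, and $\Lambda$. Let $\bar v(r)$ be the mean of $v$ on $\partial B_r$, with $\bar v(0)=v(0)$. It is a nondecreasing function, and we must show that $\bar v(R)-\bar v(0)\le4m$.

\emph{Step 1: Small mass at each scale.} Let
\[
\varepsilon(s)=\inf_{0<c<1}\{c+s^2f(1-c)\}.
\]
This function is nondecreasing and tends to $0$ as $s\to0$. By \eqref{massf},
\begin{equation}\label{smallmass}
\int_{B_s}h\le Cs^{n-2}\varepsilon(s)\qquad\text{for }s\le R .
\end{equation}
Define $\omega(R)=\varepsilon(R)$ if $n\ge3$, and $\omega(R)=\sup_{s\le R}\varepsilon(s)\log(2/s)$ if $n=2$. In both cases $\omega(R)\to0$ as $R\to0$. Indeed, let $n=2$, fix $\theta>0$, and take $c=\theta/\log(1/s)$. For small $s$, \eqref{H3} gives $f(1-c)\le e^{\theta/c}=1/s$, and hence $\varepsilon(s)\le\theta/\log(1/s)+s$.

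If $\bar v(R)\le3m$ there is nothing to prove. Otherwise, let
\[
r_0=\inf\{r\ge0:\bar v(r)\ge3m\}<R.
\]
Then $\bar v(r_0)-\bar v(0)\le3m$, and it suffices to show that $\bar v(R)-\bar v(r_0)\le m$.

\emph{Step 2: A lower bound on most annuli.} For $i\geq0$, set
\[
s_i=2^{-i}R,\qquad A_i=\{s_i/2\le|x|<s_i\},\qquad A_i^*=\{s_i/4<|x|<2s_i\}.
\]
Let $L=2^{i_0}\ge4$ be a constant, depending only on $n$ and $m$, to be chosen next. We call $i$ \emph{good} if $i\ge i_0$ and $u$ is stable in $A_i^*$, and \emph{bad} otherwise. The sets $A_i^*$ and $A_j^*$ are disjoint when $|i-j|\ge3$. Hence there are at most $i_0+3k$ bad indices.

We claim that, if $R_0$ is small enough,
\begin{equation}\label{goodann}
v\ge m\ \text{ in }A_i\qquad\text{whenever $i$ is good and }s_i>r_0 .
\end{equation}
Write $s=s_i$, and let $H$ be the harmonic function in $B_{Ls}\subset B_R$ that agrees with $v$ on the boundary. We have $0\le v\le H\le1$ and $H(0)=\bar v(Ls)\ge3m$. By the gradient estimate for harmonic functions, we can fix $L$ so that $H\ge5m/2$ in $B_{2s}$. Using \eqref{smallmass} we obtain
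\[
|\{v<2m\}\cap B_{2s}|\le\frac2m\int_{B_{Ls}}(H-v)\le\frac{(Ls)^2}{nm}\int_{B_{Ls}}h\le\frac{CL^n}{m}\,\varepsilon(R)\,s^n .
\]
For $y\in A_i$ we have $B_{s/4}(y)\subset A_i^*$. If $R_0$ is small, Lemma~\ref{lem:DG} applies in this ball and gives \eqref{goodann}.

\emph{Step 3: Summation over scales.} Let $\Gamma(s)=|\mathbb S^{n-1}|^{-1}\int_s^R\rho^{1-n}d\rho$. By the divergence theorem,
\[
\bar v(R)-\bar v(r_0)=\int_{B_R}h(x)\,\Gamma\bigl(\max\{|x|,r_0\}\bigr)\,dx .
\]
We cover $B_R\setminus\{0\}$ by $B_{r_0}$ and the annuli $A_i$ with $s_i>r_0$. On the good ones $h\le\Lambda f(1-m)$, so altogether they contribute at most $\Lambda f(1-m)R^2/(2n)$. By \eqref{smallmass}, a bad annulus contributes at most $\Gamma(s_i/2)\int_{B_{s_i}}h\le C\omega(R)$. The same bound holds for the ball $B_{r_0}$ if $r_0>0$. Therefore
\[
\bar v(R)-\bar v(r_0)\le\Lambda f(1-m)R^2+C(i_0+3k+1)\,\omega(R),
\]
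which is at most $m$ if $R_0$ is small enough.
\end{proof}

Integrating over the radii, we get $|u(x)-\fint_{B_R(x)}u|\le\delta$ for $R\le R_0$. The function $x\mapsto\fint_{B_R(x)}u$ has Lipschitz constant at most $C/R$. Thus \emph{the solutions with $\lambda\le\Lambda$ and index at most $k$ are equicontinuous on compact subsets of the domain.}

\begin{proof}[Proof of Theorem~\ref{thm:comp}]
By equicontinuity, a subsequence converges locally uniformly to a continuous function $0\le u\le1$. Multiplying the equation by $(1-u_j)\eta^2$ gives $\int|\nabla u_j|^2\eta^2\le4\int|\nabla\eta|^2$ for every cut-off $\eta$. Hence $u\in H^1_{\rm loc}$.

By convexity, $f'(t)\to+\infty$ as $t\to1^-$. From \eqref{massV} and Fatou's lemma we get $f'(u)\in L^1_{\rm loc}$, and in particular $u<1$ a.e. By \eqref{convex} and \eqref{massV}, the functions $f(u_j)$ are locally uniformly integrable. Thus $f(u_j)\to f(u)$ in $L^1_{\rm loc}$, and $u$ solves the equation.

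Fix $x\in B_1$, and suppose that $u$ is unstable in $B_\rho(x)\setminus\{x\}$ for every small $\rho$. Then we can choose $k+1$ test functions with disjoint supports and $Q_u(\xi_i)<0$. By Fatou's lemma, $Q_{u_j}(\xi_i)<0$ for all $i$ and all large $j$, which contradicts the bound on the index. Hence $u$ is stable in some punctured ball. Since $n\ge2$, a point has zero capacity, and one more application of Fatou's lemma gives stability in the whole ball.
\end{proof}

\section{Interior estimates through cylindrical coordinates}\label{sec:stable}
By adding superfluous variables, it will suffice to work in $\R^6$. Theorem~\ref{thm:stable} is a consequence of the following bound at one point.

\begin{proposition}\label{prop:point}
Let $f$ be as in Theorem~\ref{thm:stable}, and let $u\in C^2(\overline{B_1})$, with $0\le u<1$ in $\overline{B_1}$, be a stable solution of $-\Delta u=f(u)$ in $B_1\subset\R^6$. Then
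\[
F(u(0))\le C\Bigl(\|F(u)\|_{L^1(B_1)}+\|\nabla u\|_{L^2(B_1)}^2+\|u\|_{L^\infty(B_1)}^2+|\nabla u(0)|^2\Bigr)
\]
for a universal constant $C$.
\end{proposition}

We write $x=e^t\theta$, with $(t,\theta)\in\mathcal C=\R\times\mathbb S^5$ and $r=e^t$. We denote by $\nabla_S$ and $\Delta_S$ the gradient and the Laplacian on $\mathbb S^5$, and by $\langle\cdot,\cdot\rangle$ the scalar product of $L^2(\mathcal C)$. Set
\[
D=\partial_t,\qquad \cL=-D^2-\Delta_S+4,\qquad\|z\|^2=\langle\cL z,z\rangle .
\]
Note that $\|\cdot\|$ is a norm on $H^1(\mathcal C)$. On $\R^6$-valued functions, $\cL$ acts componentwise. We will use the operators
\begin{align*}
A_1&=D+1,& P_1&=4D^2+3D-2\Delta_S-1,\\
A_2&=\nabla_S,& P_2&=6(D+1)\nabla_S+2\theta\,\Delta_S ,
\end{align*}
of which $A_2$ and $P_2$ take scalar functions to $\R^6$-valued ones.

If $Y$ is a spherical harmonic of degree $\ell$, with eigenvalue $\nu=\ell(\ell+4)$, then componentwise
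\begin{equation}\label{vecLap}
-\Delta_S(Y\theta)=(\nu+5)Y\theta-2\nabla_SY,\qquad-\Delta_S(\nabla_SY)=(\nu-3)\nabla_SY-2\nu Y\theta .
\end{equation}
The first identity is the product rule. The second follows from the first, since the components of $\ell Y\theta+\nabla_SY$ are spherical harmonics of degree $\ell-1$.

For $W\in H^2(\mathcal C)$, let $W_1$ be its projection onto the spherical harmonics of degree one, and define
\[
[W]^2=\|W-W_1\|^2+\|DW_1\|_{L^2(\mathcal C)}^2,\qquad
\mathcal S_i(W)=\langle P_iW,\cL^{-1}P_iW\rangle-\langle P_iW,A_iW\rangle .
\]
The dimension enters through the following lemma.

\begin{lemma}\label{lem:symbol}
There is $c>0$ such that $\mathcal S_1(W)+\frac27\mathcal S_2(W)\ge c\,[W]^2$ for all $W\in H^2(\mathcal C)$.
\end{lemma}

\begin{proof}
Both sides are diagonalized by the functions $e^{i\tau t}Y(\theta)$. We set
\[
s=\tau^2,\qquad a=\nu+s+4,\qquad d=(a-1)^2+4s,
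\]
and compute the symbols $S_1$ and $S_2$ of the two forms.

The symbols of $\cL$, $A_1$, and $P_1$ are $a$, $1+i\tau$, and $2\nu-4s-1+3i\tau$. Hence
\begin{gather*}
S_1=\frac{(2\nu-4s-1)^2+9s}{a}-(2\nu-s-1)=\frac{N_1}{a},\\
N_1=(2\nu-1)(\nu-5)-(17\nu-22)s+17s^2 .
\end{gather*}
For $\ell=0$ we have $S_2=0$. For $\ell\ge1$ we use the orthonormal pair $(Y\theta,\nabla_SY/\sqrt\nu)$. By \eqref{vecLap}, in this basis
\[
\cL=\begin{pmatrix}a+5&-2\sqrt\nu\\-2\sqrt\nu&a-3\end{pmatrix},\qquad
P_2=\begin{pmatrix}-2\nu\\6(1+i\tau)\sqrt\nu\end{pmatrix},\qquad
A_2=\begin{pmatrix}0\\\sqrt\nu\end{pmatrix},
\]
and $\det\cL=d$. Hence
\begin{gather*}
S_2=\frac{4\nu^2(a-3)-48\nu^2+36\nu(1+s)(a+5)}{d}-6\nu=\frac{\nu N_2}{d},\\
N_2=-2(\nu-5)(\nu+27)+(28\nu+300)s+30s^2 .
\end{gather*}
Let $S=S_1+\frac27S_2$. We must show that $S\ge cs$ if $\ell=1$, and $S\ge ca$ if $\ell\ne1$.

\emph{Case $\ell=0$.} Here $S=(17s+5)(s+1)/(s+4)\ge s+1\ge a/4$.

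\emph{Case $\ell=1$.} Here $\nu=5$ and $d=(s+4)(s+16)$. Thus, for $s>0$,
\[
\frac Ss=\frac{17s-63}{s+9}+\frac{300s+4400}{7(s+4)(s+16)}\ge\frac{17s-63}{s+9}+\frac{39}{s+4}=\frac{17s^2+44s+99}{(s+4)(s+9)}\ge2 .
\]

\emph{Case $\ell\ge2$.} Write $\nu=12+p$ with $p\ge0$, so that $a=p+s+16$ and
\begin{align*}
N_1&=2p^2+37p+161-(17p+182)s+17s^2,\\
N_2&=-(2p^2+92p+546)+(28p+636)s+30s^2 .
\end{align*}
We have $aS=N_1+\frac27\varrho N_2$, where $\varrho=\nu a/d$.

If $s\ge\nu$, then $N_2>0$ and $N_1=17s(s-\nu)+22s+2p^2+37p+161\ge ca^2$, and we are done.

If $s\le\nu$, then $a(a-4)\le d\le a^2$, and hence $\nu/a\le\varrho\le1$. Since $aS$ is affine in $\varrho$, it suffices to check the two endpoint values. For $\varrho=1$, using $63ps\le7p^2+142s^2$ and $2s\le1+s^2$,
\[
7N_1+2N_2=10p^2+75p+35-(63p+2)s+179s^2\ge3p^2+36s^2+34\ge ca^2 .
\]
For $\varrho=\nu/a$, we compute
\begin{align*}
7aN_1+2\nu N_2={}&10p^3+251p^2+1971p+4928-(49p^2+975p+3993)s\\
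&+(60p+1350)s^2+119s^3 .
\end{align*}
The inequality between arithmetic and geometric means gives
\begin{gather*}
40p^2s\le8p^3+50ps^2,\qquad9p^2s\le p^3+108s^3,\qquad700ps\le245p^2+500s^2,\\
275ps\le1900p+10ps^2,\qquad3993s\le4700+850s^2 .
\end{gather*}
Adding these up, we get $7aN_1+2\nu N_2\ge p^3+11s^3+228\ge ca^3$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:point}]
For $t\le0$ we define
\[
w=\frac{u-u(0)}r,\qquad\cV=r^2f'(u)\ge0 .
\]
Then $r\Delta u=Kw$, where $K=D^2+6D+5+\Delta_S=-\cL+6D+9$. Moreover, $w\in W^{3,2}_{\rm loc}$, because $\Delta u\in C^1$.

\emph{Step 1: An improved stability inequality.} Testing stability with $r^{-2}z$, we obtain
\[
q(z):=\|z\|^2-\int\cV|z|^2\ge0
\]
for all $z\in H^1(\mathcal C)$, scalar or vector valued, that vanish for $t\ge0$. Since $\cV\ge0$, we also have $q(z)\le\|z\|^2$.

Let $T_0\ge1$ be a universal constant to be chosen later. Let $0\le\psi(t)\le1$ equal $1$ for $t\le-T_0$ and $0$ for $t\ge0$, with $|\psi'|\le2/T_0$. Take $\xi\in H^2(\mathcal C)$ with compact support in $\{t\le-T_0\}$, let $\zeta\in H^1(\mathcal C)$ be arbitrary, and set $R=(\cL-\cV)\xi$. Expanding $q(\xi-\psi\zeta)\ge0$ and using $q(\psi\zeta)\le\|\psi\zeta\|^2$, we find
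\begin{equation}\label{improved}
2\langle R,\zeta\rangle-\|\zeta\|^2\le\langle R,\xi\rangle+\frac C{T_0}\|\zeta\|^2_{H^1(\{t>-T_0\})} .
\end{equation}

\emph{Step 2: The test functions.} The radial and tangential parts of the identity $f'(u)\nabla u=-\nabla\Delta u$ read
\[
\cV A_1w=-(D-1)Kw,\qquad\cV A_2w=-\nabla_SKw .
\]
By \eqref{vecLap}, $\cL\nabla_S-\nabla_S\cL=-3\nabla_S+2\theta\Delta_S$. Since $K=-\cL+6D+9$, it follows that
\begin{equation}\label{APid}
(\cL-\cV)A_iw=P_iw,\qquad i=1,2 .
\end{equation}

For $T>T_0+2$, let $0\le\chi(t)\le1$ be smooth, supported in $[-T,-T_0]$, and equal to $1$ on $[-T+1,-T_0-1]$, with first and second derivatives bounded by a universal constant. Set
\[
J=\bigl([-T,-T+1]\cup[-T_0-1,-T_0]\bigr)\times\mathbb S^5,\qquad E=\|w\|_{H^1(J)},\qquad W=\chi w .
\]
In Steps 2 and 3, constants do not depend on $T$ or $T_0$. We apply \eqref{improved} with
\[
\xi_i=\chi A_iw,\qquad\zeta_i=\cL^{-1}P_iW .
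\]
By \eqref{APid}, $R_i=\chi P_iw-2\chi'DA_iw-\chi''A_iw$. The commutators $[P_i,\chi]$ are first order operators with coefficients supported in $J$, while $[A_1,\chi]=\chi'$ and $[A_2,\chi]=0$. Hence, after one integration by parts in each of the terms containing second derivatives of $w$ multiplied by $\chi'$,
\[
|\langle R_i-P_iW,\zeta_i\rangle|\le CE\|\zeta_i\|_{H^1(J)}
\]
and
\[
\langle R_i,\xi_i\rangle=\langle\chi P_iw,\chi A_iw\rangle+\int(\chi')^2|A_iw|^2=\langle P_iW,A_iW\rangle+O(E^2).
\]
Since $\|\zeta_i\|^2=\langle P_iW,\zeta_i\rangle$, inequality \eqref{improved} becomes
\begin{equation}\label{Sbound}
\mathcal S_i(W)\le CE^2+CE\|\zeta_i\|_{H^1(J)}+\frac C{T_0}\|\zeta_i\|^2_{H^1(\{t>-T_0\})} .
\end{equation}

\emph{Step 3: Absorbing the errors.} Using $\Delta_SW_1=-5W_1$ and \eqref{vecLap}, we have
\[
P_1W_1-\cL W_1=(5D+3)DW_1,\qquad P_2W_1-\cL\nabla_SW_1=(D+6)\nabla_SDW_1 .
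\]
The right-hand sides are bounded in $H^{-1}(\mathcal C)$ by $C\|DW_1\|_{L^2}$, since the harmonics of degree one form a finite dimensional space. Also, $P_i$ is bounded from $H^1$ to $H^{-1}$. Therefore
\[
\|\zeta_1-W_1\|+\|\zeta_2-\nabla_SW_1\|\le C[W].
\]
The functions $W_1$ and $\nabla_SW_1$ vanish for $t>-T_0$, and their $H^1(J)$ norms are at most $CE$. From \eqref{Sbound} and Lemma~\ref{lem:symbol} we deduce
\[
c\,[W]^2\le CE^2+CE\,[W]+\frac C{T_0}[W]^2 .
\]
We now fix $T_0$ large, and conclude that $[W]\le CE$.

\emph{Step 4: The Pohozaev identity.} Observe that $Kw\,A_1w=r\Delta u\,u_r=-D(F(u))$. Commuting with $\chi$ as in Step 2, we get
\[
\int_{\mathcal C}(\chi^2)'F(u)=\langle\chi Kw,\chi A_1w\rangle=\langle KW,A_1W\rangle+O(E^2).
\]
Since $\int|\nabla_SW_1|^2=5\int W_1^2$, we have
\[
\langle KW,A_1W\rangle=\int_{\mathcal C}\bigl\{5(DW)^2+5W^2-|\nabla_SW|^2\bigr\}\le5[W]^2\le CE^2 .
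\]
Finally, we let $T\to\infty$. The part of $\int(\chi^2)'F(u)$ near $t=-T$ converges to $|\mathbb S^5|F(u(0))$. The part near $t=-T_0$ is bounded in absolute value by $C\|F(u)\|_{L^1(B_1)}$. As $t\to-\infty$, $w$ converges to $\nabla u(0)\cdot\theta$ together with its first derivatives. Hence
\[
\limsup_{T\to\infty}E^2\le C\bigl(\|\nabla u\|^2_{L^2(B_1)}+\|u\|^2_{L^\infty(B_1)}+|\nabla u(0)|^2\bigr),
\]
and the proposition follows.
\end{proof}

To remove the term $|\nabla u(0)|^2$, we choose the center suitably.

\begin{proof}[Proof of Theorem~\ref{thm:stable}]
Adding variables preserves the equation and stability, so we may assume $n=6$. Let $M=\|u\|_{L^\infty(B_{7/8})}$, which we may assume positive. By \cite[Theorem 1.2]{CFRS}, stable solutions with $f\ge0$ in dimensions $n\le9$ satisfy $\|u\|_{L^\infty(B_{1/2})}\le C\|u\|_{L^1(B_1)}$. A covering argument gives $M\le C\|u\|_{L^1(B_1)}$.

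Let $\eta$ be a cut-off for $B_{3/4}$ in $B_{7/8}$. We multiply the equation by $\eta$ and by $(M-u)\eta^2$, and use that $F(u)\le Mf(u)$. This gives
\[
\int_{B_{3/4}}\bigl\{F(u)+|\nabla u|^2\bigr\}\,dx\le CM^2 .
\]
Given $y\in B_{1/2}$, let $x_0$ be a maximum point of $u(x)-100M|x-y|^2$ in $\overline{B_{1/8}(y)}$. This function is negative on the boundary of the ball and nonnegative at $y$. Thus $x_0$ is an interior point, $u(x_0)\ge u(y)$, and $|\nabla u(x_0)|\le25M$. Proposition~\ref{prop:point}, rescaled to $B_{1/8}(x_0)\subset B_{3/4}$, yields $F(u(y))\le F(u(x_0))\le CM^2$.
\end{proof}

The limits given by Theorem~\ref{thm:comp} are only weak solutions. We approximate them from below by classical ones, following a standard scheme (cf.\ \cite{BV} and \cite[Section 4]{CFRS}).

\begin{lemma}\label{lem:weak}
Let $n\le6$ and assume \eqref{H1} and \eqref{H2}. Let $u\in C(B_\rho)\cap H^1_{\rm loc}(B_\rho)$, with $0\le u\le1$ and $f(u),f'(u)\in L^1_{\rm loc}(B_\rho)$, be a stable distributional solution of $-\Delta u=\lambda f(u)$. Then $u(0)<1$.
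\end{lemma}

\begin{proof}
We absorb $\lambda$ into $f$ and set $B=B_{\rho/2}$. For $\varepsilon\in(0,1/2)$, consider the equation $-\Delta U=(1-\varepsilon)f(U)$. The function $(1-\varepsilon)u\le1-\varepsilon$ is a supersolution, and $0$ is a subsolution. By monotone iteration there is a solution $u_\varepsilon\in C^2(B)$ with
\[
0\le u_\varepsilon\le(1-\varepsilon)u,\qquad z_\varepsilon:=(1-\varepsilon)u-u_\varepsilon\in H_0^1(B).
\]
It is stable, because $f'(u_\varepsilon)\le f'(u)$. By Theorem~\ref{thm:stable} and \eqref{H2}, the functions $u_\varepsilon$ stay uniformly away from $1$ on compact subsets of $B$. Hence, along a sequence $\varepsilon\to0$, they converge locally uniformly to a function $\underline u\le u$ with $\underline u<1$ in $B$.

We have
\[
\int_B|\nabla z_\varepsilon|^2=(1-\varepsilon)\int_B\bigl(f(u)-f(u_\varepsilon)\bigr)z_\varepsilon\le\int_Bf(u).
\]
Thus $z=u-\underline u$ belongs to $H_0^1(B)$. By dominated convergence and convexity,
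\[
\int_B|\nabla z|^2\le\int_B\bigl(f(u)-f(\underline u)\bigr)z\le\int_Bf'(u)z^2 .
\]
Extend $z$ by zero to $B_\rho$. By approximation, $Q_u\ge0$ on bounded $H^1$ functions with compact support in $B_\rho$, and we have just seen that $Q_u(z)\le0$. Hence $z$ minimizes $Q_u$, and $-\Delta z=f'(u)z\ge0$ in $B_\rho$. Since $z$ is nonnegative and vanishes on an open set, $z\equiv0$. Therefore $u(0)=\underline u(0)<1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:int}]
If the statement were false, there would be solutions $u_j$ of index at most $k$, with $\lambda_j\to\lambda>0$, and points $x_j\to x_*\in\overline{B_{1/2}}$ with $u_j(x_j)\to1$. By Theorem~\ref{thm:comp}, a subsequence converges locally uniformly to a weak solution $u$ that is stable near $x_*$. Then $u(x_*)=1$, which contradicts Lemma~\ref{lem:weak}.
\end{proof}

\section{Estimates up to the boundary}\label{sec:bdry}

\begin{proof}[Proof of Theorem~\ref{thm:glob}]
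Since $u<1$ and $-\Delta u\ge\lambda f(0)$, comparison with the torsion function of $\Omega$ gives $\lambda\le\Lambda$, for some $\Lambda$ depending only on $\Omega$ and $f(0)$.

\emph{Step 1: A neighborhood of the boundary.} Let $\sigma\in(0,1)$ be the proportion of the sphere $\partial B_{1/2}$ that lies in $B_{3/4}(e_1)$, and set $m=\sigma/15$. Write $\rho(x)=\dist(x,\partial\Omega)$. We claim that
\begin{equation}\label{collar}
u<1-m\qquad\text{in }\{\rho<d_0\}
\end{equation}
for some $d_0>0$ depending only on $\Omega$, $f$, and $k$.

Suppose that $\{u\ge1-m\}$ is not empty. Let $x_0$ be a point of this set closest to $\partial\Omega$, and assume that $d=\rho(x_0)$ is small. In the strip $\{0<\rho<d\}$ we have $-\Delta u\le\Lambda f(1-m)$ and $|\Delta\rho|\le C_\Omega$. Consider
\[
\Psi=\frac\rho d+M\rho(d-\rho),\qquad M=\frac{C_\Omega}d+\Lambda f(1-m).
\]
If $C_\Omega d\le1$, then $-\Delta\Psi\ge2M-C_\Omega(1/d+Md)\ge\Lambda f(1-m)$ in the strip, and $\Psi\ge u$ on its boundary. Hence $u\le\rho/d+Md^2$ in the strip. For $d$ small, this gives $u\le4/5$ in $\{\rho<3d/4\}$.

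That set contains at least a proportion $\sigma$ of $\partial B_{d/2}(x_0)$. Therefore the mean of $u$ on this sphere is at most $1-\sigma/5=1-3m$. If $d$ is small, Proposition~\ref{prop:mean} with $\delta=m$ and $R=d/2$ yields $u(x_0)\le1-2m$, a contradiction. This proves \eqref{collar}.

\emph{Step 2: Conclusion.} Suppose that $(\lambda_j,u_j)$ are solutions of index at most $k$ with $\max u_j\to1$ and $\lambda_j\to\lambda\in[0,\Lambda]$. By \eqref{collar}, the maxima are attained in the compact set $\Omega_0=\{\rho\ge d_0\}$ for large $j$. If $\lambda>0$, we contradict Theorem~\ref{thm:int} after covering $\Omega_0$ with finitely many balls.

If $\lambda=0$, we use \eqref{massf} on such a covering, letting first $j\to\infty$ and then $c\to0$. Together with \eqref{collar}, this shows that $\int_\Omega\lambda_jf(u_j)\to0$. Hence $u_j\to0$ in $L^1(\Omega)$. By equicontinuity, $u_j\to0$ uniformly on $\Omega_0$, which is again a contradiction.
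\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor}]
(i) Let $\Sigma$ be the component in the statement, regarded as a subset of $[0,\infty)\times\{u\in C(\overline\Omega):\max u<1\}$. At $\lambda=0$ the only solution is $u=0$, and it has nonzero Leray-Schauder degree. By the continuation theorem (see \cite{R}), $\Sigma$ is not compact. Since $\lambda\le\Lambda$, this means that $\sup_\Sigma\max u=1$. By Theorem~\ref{thm:glob}, the index is unbounded on $\Sigma$.

The $k$-th eigenvalue of $-\Delta-\lambda f'(u)$ is thus a continuous function on $\Sigma$ that is positive at $(0,0)$ and negative somewhere else. Hence it vanishes at some point. Only finitely many eigenvalues can vanish at a given solution, so there are infinitely many degenerate solutions.

(ii) All solutions are radial and decreasing \cite{GNN}. Let $U(r,s)$ be the radial solution of $-\Delta U=f(U)$ with $U(0,s)=s$, and let $r(s)$ be its first zero. Then $\lambda(s)=r(s)^2$, and $\lambda'(s)$ has the sign of $U_s(r(s),s)$.

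For a radial decreasing solution, $-u_r$ is a positive solution of the linearized radial equation with the additional potential $(n-1)/r^2$. Hence $Q_u\ge0$ on functions with zero spherical means, and the index is the number of negative radial eigenvalues. These eigenvalues, $\mu_1(s)<\mu_2(s)<\cdots$, are simple and continuous in $s$.

For each $k\geq1$, the open sets $\{\mu_k<0\}$ and $\{\mu_{k+1}>0\}$ cover $(0,1)$. The first contains the values of $s$ close to $1$, by Theorem~\ref{thm:glob}, and the second contains those close to $0$. Therefore they share a point $s_k$. By Sturm's theorem, $U_s(\cdot,s_k)$ has exactly $k$ zeros in $(0,r(s_k))$ and does not vanish at $r(s_k)$. Thus $\lambda'(s_k)$ has sign $(-1)^k$. Finally $s_k\to1$, since the index is bounded when $s$ stays away from $1$.

(iii) Let $C<1$ be the constant in Theorem~\ref{thm:glob}. The difference $z$ of two solutions of index at most $k$ satisfies $\int|\nabla z|^2\le\lambda f'(C)\int z^2$. By Poincar\'e's inequality, $z=0$ if $\lambda$ is small.
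\end{proof}

\appendix
\section{On the growth condition in the plane}

\begin{proof}[Proof of Theorem~\ref{thm:2d}]
The radial solution of $-\Delta U=U_+$ in $\R^2$ with $U(0)=1$ agrees with the Bessel function $J_0$ up to its first zero, $2.40\ldots$. We can therefore fix a convex $\varphi\in C^\infty(\R)$, with $\varphi=0$ on $(-\infty,0]$ and $0\le\varphi'\le1$, so close to $t_+$ that the radial solution of
\[
-\Delta U=\varphi(U),\qquad U(0)=1,
\]
has a first zero $\rho_0<3$. Let $b=-\rho_0U'(\rho_0)>0$.

\emph{Step 1: Adding one spike.} Let $g\in C^\infty(\R)$ be convex and nondecreasing, with $g=1$ on $(-\infty,1/2]$, and let $M$ be a bound for $g$ and $g'$ on $(-\infty,1]$. For $\delta>0$ small and $\kappa\in[\frac5{8b},\frac7{8b}]$, set
\[
K=e^{2\kappa/\delta},\qquad\tilde g(t)=g(t)+K\delta\,\varphi\Bigl(\frac{t-1+2\delta}\delta\Bigr).
\]
Let $u$ be the radial solution of $-\Delta u=\tilde g(u)$ with $u(0)=1-\delta$. It is decreasing in $r$. Below, $o(1)$ refers to $\delta\to0$, uniformly in $\kappa$.

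The function $U_\delta(\rho)=\bigl(u(\rho/\sqrt K)-1+2\delta\bigr)/\delta$ satisfies $U_\delta(0)=1$ and $-\Delta U_\delta=\varphi(U_\delta)+O(M/(K\delta))$. Hence it converges to $U$ in $C^1_{\rm loc}$. It follows that $u(r_1)=1-2\delta$ at a radius $r_1$ with
\[
r_1=(\rho_0+o(1))e^{-\kappa/\delta},\qquad q:=-r_1u'(r_1)=\delta\,(b+o(1)).
\]
For $r\ge r_1$ we have
\begin{equation}\label{tail}
u(r)=1-2\delta-q\log\frac r{r_1}-\int_{r_1}^rg(u(s))\,s\log\frac rs\,ds .
\end{equation}
At $r_2=e^{-1/(16b\delta)}>r_1$ this gives $u(r_2)\le1-b\kappa+\frac1{16}+o(1)<\frac12$. Thus $g(u)=1$ for $r\ge r_2$. Since $r_2\to0$ and $\int_0^1s\log(1/s)\,ds=1/4$, formula \eqref{tail} yields
\[
u(1)=\tfrac34-b\kappa+o(1).
\]
For small $\delta$, we can therefore choose $\kappa$ so that $u(1)=0$.

\emph{Step 2: The index.} As in the proof of Corollary~\ref{cor}(ii), only radial functions contribute to the index. We have
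\[
\tilde g'(u)\le K\mathbf 1_{B_{r_1}}+M\mathbf 1_{B_{r_2}} .
\]
The first positive radial Neumann eigenvalue of the unit disk is $14.68\ldots$, and $Kr_1^2<9$ for small $\delta$. Hence every radial $\xi\in H_0^1(B_1)$ with zero mean on $B_{r_1}$ satisfies
\[
\int_{B_1}\tilde g'(u)\xi^2\le\frac9{14}\int_{B_1}|\nabla\xi|^2+CMr_2\|\xi\|_{L^4(B_1)}^2\le\int_{B_1}|\nabla\xi|^2
\]
for small $\delta$. Such functions form a subspace of codimension one among radial functions, so $\ind(u,B_1)\le1$.

\emph{Step 3: Iteration.} Let $f_0\equiv1$ and $\delta_0=1/2$. Given $f_{j-1}$, apply the previous steps to $g=f_{j-1}$. We take $\delta_j\le\delta_{j-1}/4$ so small that, in addition, $K_j\ge M$ and $K_j\delta_j^2\ge j$. Call $f_j=\tilde g$ and $u_j=u$.

The limit $f=\lim f_j$ agrees with $f_j$ on $[0,1-2\delta_{j+1}]$, an interval that contains the range of $u_j$. Hence $f$ is smooth on $[0,1)$, satisfies \eqref{H1} and $f(0)=1$, and every $u_j$ solves $-\Delta u_j=f(u_j)$ with index at most one and $u_j(0)=1-\delta_j\to1$. Next,
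\[
\int_0^1f\ge K_j\delta_j^2\int_0^2\varphi\to+\infty,
\]
which is \eqref{H2}. Finally, for $1-2\delta_j\le t<1-2\delta_{j+1}$ we have $f(t)\le3K_j$, and so
\[
(1-t)\log f(t)\le2\delta_j\log3+4\kappa_j\le C. \qedhere
\]
\end{proof}

\end{document}
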